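\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\g}{\mathfrak g}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\title{\bf Covariance of Kontsevich's quantization\\ and complex Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Kontsevich's quantization turns Poisson--Lie symmetry into quantum group symmetry. A star product on a smooth affine variety acted on by a simple group $G$ is covariant under $\cO_q(G)$, $q=e^\hbar$, if and only if its Kontsevich class contains a covariant Poisson structure. As an application we compute, by generators and relations, the Kontsevich quantization of every covariant Poisson structure on a complex Grassmannian.
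\end{abstract}

\section{Introduction}

Ciccoli and Sheu \cite{CS} realized a family $\tau_c$ of covariant Poisson structures on complex Grassmannians, found in \cite{KRR}, as quotients of the standard Poisson--Lie group $SU(n)$ by coisotropic subgroups. These brackets are the classical limits of the quantum Grassmannians of \cite{NDS}, and the expectation behind \cite{CS} is that the Poisson geometry governs the quantum algebra. Now every Poisson structure has a quantization of its own, given by Kontsevich's formality theorem \cite{Ko1}, whose definition involves no group. Does this canonical quantization remember a Poisson action? On a Grassmannian, does it give back the $q$--deformation?

In this paper we answer both questions. Let $G$ be a simply connected simple complex group with its standard Poisson structure, and let $M$ be any smooth affine $G$--variety, homogeneous or not. Our main result, Theorem \ref{main}, says that a deformation of $\cO(M)$ is covariant under the Drinfeld--Jimbo quantum group with $q=e^\hbar$ exactly when it is the canonical quantization of a covariant formal Poisson structure. From it we deduce (Theorem \ref{grass}) that the canonical quantization of $\tau_c$ on $Gr_k^n\C$ is generated by a matrix $L$ satisfying the reflection equation and
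\[
\bigl(L-q^{k}(1-c)\bigr)\bigl(L+q^{n-k}c\bigr)=0 .
\]

The difficulty is that Kontsevich's construction is functorial for \'etale maps, but not for general Poisson maps such as an action $G\times M\to M$. The graph of such a map is coisotropic, and the quantization of coisotropic submanifolds is obstructed \cite{CF,Wi}. For actions preserving the bracket and a connection there is the equivariant formality theorem of \cite{Do}. For Poisson actions, covariant quantizations of many homogeneous spaces and moduli spaces have been built from associators or from quantum groups \cite{EK,DGS,DM1,LBS}, without being compared with the canonical one. Explicit computations of the canonical quantization are rare. They include constant, linear and toric brackets, and the quadratic brackets treated in \cite{MPS}, to which we refer for the toric case.

In Section 2 we recall the canonical quantization of a variety with $H^1(\cO)=H^2(\cO)=0$ and study its behaviour under products and anti--Poisson involutions.

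In Section 3 we quantize Poisson actions. The idea is to compactify the fibres of the action map by means of the dressing action. The action then factors as an \'etale map followed by a projection with projective fibres, and such a projection does not change the algebra of global functions. Projective compactifications were used by Kontsevich \cite{Ko2} for a different purpose. The argument applies to many Poisson groups besides the standard ones.

In Section 4 we specialize to the standard structure and prove the covariance criterion. The last section treats complex Grassmannians.

\section{Canonical quantization}

All varieties are smooth and complex. A \emph{deformation} of an algebra $R$ is a flat and complete $\C[[\hbar]]$--algebra $A$ with an identification $A/\hbar A=R$. Isomorphisms of deformations are the identity modulo $\hbar$, unless they are said to lift another map. Tensor products are completed. Poisson structures are allowed to be formal series $\sigma=\sigma_0+\hbar\sigma_1+\cdots$.

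\subsection{Gauges}

We use Kontsevich's construction \cite{Ko1,Ko2} in the form given in \cite{CFT}. For the algebraic setting see \cite{Ye,VdB}.

Let $(X,\sigma)$ be a Poisson variety, and let $X^{\rm aff}\to X$ be the bundle of formal coordinate systems modulo linear changes. By a \emph{frame bundle} we mean a scheme $Z\to X$, locally the product of $X$ with an affine space of finite or countable dimension, together with a map $Z\to X^{\rm aff}$ over $X$. Let $\cW^\bullet$ be the sheaf on $X$ of power series in $\hbar$ whose coefficients are differential forms on $Z$ with values in the infinite jets of functions on $X$.

Apply Kontsevich's formality morphism to the sum of the Taylor expansion of $\hbar\sigma$ and the Maurer--Cartan form. The graphs with two, one and no ground vertices give respectively an associative product $\star$ on $\cW^\bullet$, a derivation $D$ of degree one, and a section $F$ of $\hbar\cW^2$. They satisfy
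\[
D^2=[F,\cdot\,]_\star,\qquad DF=0
\]
(\cite[Section 4.1]{CFT}). We normalize so that $[a,b]_\star=\hbar\,\sigma_0(da,db)+O(\hbar^2)$. Modulo $\hbar$ the complex $(\cW^\bullet,D)$ is a resolution of $\cO_X$, by the Poincar\'e lemma for the fibres of $Z$ and for the jet variables. Its terms are acyclic on affine open sets.

A \emph{gauge} is a locally free right $\cW^0$--module $\cE$ of rank one with a connection $\nabla:\cE\to\cE\otimes\cW^1$ such that
\[
\nabla(ea)=(\nabla e)a+e\,Da,\qquad \nabla^2e=-eF,
\]
together with an identification of $(\cE,\nabla)$ with $(\cW^0,D)$ modulo $\hbar$. On an affine open set one can write $\nabla=D+\gamma\,\star$, where $\gamma\in\hbar\cW^1$ solves Fedosov's equation
\begin{equation}\label{fedosov}
F+D\gamma+\gamma\star\gamma=0 .
\end{equation}
An isomorphism of gauges is a horizontal module isomorphism which is the identity modulo $\hbar$. We denote by $Q(X)$, or $Q(X,\sigma)$, the algebra of global horizontal endomorphisms of a gauge. We call $X$ \emph{acyclic} if $H^1(X,\cO_X)=H^2(X,\cO_X)=0$.

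\begin{lemma}\label{gauge}
On an acyclic Poisson variety gauges exist and any two are isomorphic. The algebra $Q(X)$ is a deformation of $H^0(X,\cO_X)$, and the automorphism group of a gauge is $1+\hbar Q(X)$. Gauges and their isomorphisms, given modulo $\hbar^N$, can always be lifted.
\end{lemma}

\begin{proof}
Lift a gauge from order $\hbar^N$ to order $\hbar^{N+1}$ on each member of an affine cover. The errors in the cocycle condition for the transition functions, in the gluing of $\nabla$, and in (\ref{fedosov}) form a $2$--cocycle of the \v Cech complex of $(\cW^\bullet/\hbar,D)$. This complex computes $H^\bullet(X,\cO_X)$, so the errors can be removed. In the same way, the obstruction to lifting a horizontal homomorphism between two gauges lies in $H^1(X,\cO_X)=0$, and two lifts differ by an element of $H^0(X,\cO_X)$. All the statements follow.
\end{proof}

We will use the following facts.

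\begin{itemize}
\item[(1)] An \'etale Poisson map $f:X'\to X$, covered by a map of frame bundles, preserves $\star$, $D$ and $F$. Hence gauges can be pulled back, compatibly with composition. For acyclic varieties we obtain a homomorphism $Q(X)\to Q(X')$ lifting $f^*$. In particular $Q(X)$ does not depend on the frame bundle.

\item[(2)] For affine $X$, Kontsevich's theorem says that $\sigma\mapsto Q(X,\sigma)$ is a bijection from Poisson structures, modulo formal diffeomorphisms $\exp(\hbar\xi)$, to isomorphism classes of deformations of $\cO(X)$. The class of $\sigma$ is the \emph{Kontsevich class} of the deformation, and $Q(X,\sigma)$ is the \emph{canonical quantization} of $\sigma$. It is given by a bidifferential star product. If $X$ is defined over $\mathbb R$, this product restricts to Kontsevich's star product on the manifold of real points.

\item[(3)] All of this holds modulo $\hbar^N$ when $[\hbar\sigma,\hbar\sigma]=0$ modulo $\hbar^N$. Adding $\hbar^{N-1}\beta$ to $\hbar\sigma$ changes nothing modulo $\hbar^{N-1}$, and adds $\hbar^{N-1}\beta$ to the commutator of $Q(X)$. Suppose that $X$ is affine and that $Q(X,\sigma)$, defined modulo $\hbar^N$, extends to a deformation modulo $\hbar^{N+1}$. By (2) some lift of $\hbar\sigma$ is then Poisson modulo $\hbar^{N+1}$. Hence so is every lift, because the term of order $\hbar^N$ does not contribute to the Schouten bracket at that order.

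\item[(4)] Let $X$ be a torus with $\{x_i,x_j\}=\lambda_{ij}x_ix_j$, and take $Z=X$ with logarithmic coordinates. The bivector and the Maurer--Cartan form are constant, so $\star$ is the Moyal product, $D$ is undeformed and $F=0$. Thus $Q(X)$ is the quantum torus with relations $z_iz_j=e^{\hbar\lambda_{ij}}z_jz_i$.
\end{itemize}

\subsection{Products and involutions}

On a product of Poisson varieties we will always use the product of the frame bundles. Recall that the weight of a graph with $p$ aerial and $m$ ground vertices is the integral of a product of angle forms, one for each edge, over a configuration space $C_{p,m}$ of dimension $2p+m-2$.

\begin{lemma}\label{product}
Gauges $\cE'$ on $X'$ and $\cE''$ on $X''$ define a gauge $\cE'\boxtimes\cE''$ on $X'\times X''$. This operation is functorial and associative, and it commutes with pull--backs. For acyclic varieties, $Q(X'\times X'')=Q(X')\otimes Q(X'')$.
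\end{lemma}

\begin{proof}
The bivector and the Maurer--Cartan form of the product are sums of terms coming from the two factors. Label each aerial vertex by its factor. An edge joining differently labelled vertices contributes zero. So we need only consider unions of two graphs, with $p'$ and $p''$ aerial vertices, which share just the ground vertices.

If $m=2$, place the ground vertices at $0$ and $1$. The weight is then the product of the two weights. If $m\le1$ and $p',p''>0$, the integrand is pulled back from $C_{p',m}\times C_{p'',m}$. This space has smaller dimension than $C_{p'+p'',m}$, so the weight vanishes.

Therefore the natural map $\cW'\otimes\cW''\to\cW$ is multiplicative and commutes with $D$, and $F=F'+F''$. Extending scalars along it gives $\cE'\boxtimes\cE''$. The resulting homomorphism $Q(X')\otimes Q(X'')\to Q(X'\times X'')$ is the K\"unneth isomorphism modulo $\hbar$.
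\end{proof}

A zero of a Poisson structure need not give a character of its quantization \cite{Wi}. It does in the following case.

\begin{lemma}\label{character}
Let $X$ be affine, and let $\iota$ be an anti--Poisson involution of $X$ with a fixed point $x$ at which $d\iota=-1$. Then evaluation at $x$ lifts to a character $\varepsilon:Q(X)\to\C[[\hbar]]$.
\end{lemma}

\begin{proof}
The reflection $z\mapsto-\bar z$ of the upper half plane changes the sign of each angle form and reverses the order of the ground vertices. It multiplies the orientation of $C_{p,m}$ by $(-1)^p$ for $m=1,2$, and by $(-1)^{p+1}$ for $m=0$. Our graphs have $2-m$ vertices carrying vector fields, and the other aerial vertices carry $\sigma$. It follows that replacing $\sigma$ by $-\sigma$ replaces $(\star,D,F)$ by $(\star^{op},D,-F)$. Replacing $\gamma$ by $-\gamma$ in (\ref{fedosov}), we get $Q(X,-\sigma)\simeq Q(X,\sigma)^{op}$.

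Hence $\iota^*$ lifts to an anti--automorphism $I$ of $Q(X)$. After composing it with $\exp(-\frac12\log I^2)$ we may assume $I^2=1$.

Let $\varepsilon$ be an $I$--invariant linear functional which lifts evaluation at $x$ and is multiplicative modulo $\hbar^N$. The coefficient $c(a,b)$ of $\hbar^N$ in $\varepsilon(ab)-\varepsilon(a)\varepsilon(b)$ is a Hochschild $2$--cocycle of $\cO(X)$ with values in $\C_x$. Its class is its skew part, an element of $\wedge^2T_xX$. We have $c(a,b)=c(\iota^*b,\iota^*a)$, and $\iota$ acts trivially on $\wedge^2T_xX$. So the class equals its own negative, and $c$ is a coboundary. Correcting $\varepsilon$ at order $\hbar^N$ and averaging with $\varepsilon\circ I$ gives an $I$--invariant functional which is multiplicative modulo $\hbar^{N+1}$. We conclude by induction.
\end{proof}

\section{Quantization of Poisson actions}

Let $(G,\pi)$ be a connected affine algebraic Poisson group, with $\pi$ independent of $\hbar$. A bivector $\sigma$ on a $G$--variety $M$ is \emph{covariant} if the action $G\times M\to M$ sends $\pi\oplus\sigma$ to $\sigma$. Two covariant bivectors differ by an invariant one. If $\sigma$ is covariant and Poisson we call $M$ a Poisson $G$--variety.

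\subsection{Dressing compactifications}

Let $e_a$ be a basis of $\g$ and let $\theta^a$ be the dual basis of right invariant $1$--forms on $G$. The vector fields $\xi^a=\pi(\theta^a,\cdot\,)$ are the dressing vector fields. A \emph{dressing compactification} of $G$ is a connected smooth projective $G$--variety $Y$ with a point $y_0$, such that $g\mapsto gy_0$ is \'etale and each $\xi^a$ is the pull--back of a regular vector field $\xi^a_Y$ on $Y$. Such a $Y$ is unirational, so
\begin{equation}\label{unirational}
H^0(Y,\cO_Y)=\C,\qquad H^i(Y,\cO_Y)=0\quad(i>0).
\end{equation}

\noindent{\bf Examples:}
\begin{enumerate}
\item Suppose that the double $\g\oplus\g^*$ is the Lie algebra of a connected affine algebraic group $\mathbf D$ containing $G$ and a dual group $G^*$ as closed subgroups. The map $G\to\mathbf D/G^*$ is \'etale, and up to sign the dressing vector fields are induced by the action of $\g^*$ on $\mathbf D/G^*$ \cite{LW}. Embed $\mathbf D/G^*$ as an orbit in a projective space and resolve its closure equivariantly. The result is a dressing compactification.
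\item For the standard structure on a semisimple group this applies with $\mathbf D=G\times G$. Here $G^*$ consists of the pairs in $B_+\times B_-$ whose components in the maximal torus are inverse to each other.
\end{enumerate}

Fix a dressing compactification. The bivector in the next lemma is a mixed product in the sense of \cite{LM}.

\begin{lemma}\label{mixed}
For a Poisson $G$--variety $(M,\sigma)$, the variety $\mathsf T(M)=Y\times M$ with the diagonal action has a unique structure of Poisson $G$--variety for which the \'etale map
\[
j_M:G\times M\to \mathsf T(M),\qquad (g,x)\mapsto(gy_0,gx),
\]
is Poisson. The construction is functorial for equivariant Poisson maps. If $G$ acts trivially on $M'$, then $\mathsf T(M\times M')=\mathsf T(M)\times M'$.
\end{lemma}

\begin{proof}
The right invariant vector fields on $G$ generate left translations. So $\pi=\sum_a e_a\otimes\xi^a$ is the pull--back of the regular bivector $\pi_Y=\sum_a(e_a)_Y\otimes\xi^a_Y$.

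Let $f,f'$ be local functions on $M$ and let $h$ be a local function on $Y$. On $G\times M$ we have $\{f(gx),f'(gx)\}=\{f,f'\}(gx)$ by covariance, and
\[
\{f(gx),h(gy_0)\}=\sum_a(e_af)(gx)\,(\xi_Y^ah)(gy_0).
\]
Thus $j_M$ sends $\pi\oplus\sigma$ to the regular bivector $\pi_Y+\sigma+\sum_a(e_a)_M\wedge\xi^a_Y$. The map $j_M$ is dominant, and it is equivariant for the Poisson action of $G$ on the first factor of $G\times M$. Hence this bivector is Poisson and covariant. The last two statements are clear from the formula.
\end{proof}

For indices $0\le i<j\le3$ we set
\[
X_{ij}=\mathsf T^{\,j-i-1}(G)=Y^{j-i-1}\times G,
\]
and for $0\le i\le 3$ we set $M_i=\mathsf T^{\,3-i}(M)=Y^{3-i}\times M$. Applying powers of $\mathsf T$ to the maps of Lemma \ref{mixed} gives \'etale Poisson maps
\begin{equation}\label{compose}
X_{ij}\times X_{jk}\to X_{ik},\qquad X_{ij}\times M_j\to M_i .
\end{equation}
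Both are given by $((y,g),x)\mapsto(y,gy_0,gx)$, where $y\in Y^{j-i-1}$. This composition law is associative, since both ways of composing $(y,g)$, $(y',g')$ and $x$ give $(y,gy_0,gy',gg'y_0,gg'x)$. It induces an associative law on the bundles of formal coordinates.

Let $M$ be affine. By (\ref{unirational}) all these varieties and their products are acyclic. The global functions on $X_{ij}$ and $M_i$ are $\cO(G)$ and $\cO(M)$. On global functions the maps (\ref{compose}) induce the coproduct of $\cO(G)$ and its coaction on $\cO(M)$.

\subsection{The coproduct}

We first need a coproduct on $Q(G)$ which is adapted to the maps (\ref{compose}). As in \cite{Se}, it comes from quantizing a version of the nerve of $G$. In formulas we omit pull--backs along (\ref{compose}) and identity factors. By Lemma \ref{product}, isomorphisms of gauges involving disjoint sets of factors commute.

Choose gauges $\cE_{ij}$ on $X_{ij}$. The algebras $H_{ij}=Q(X_{ij})$ are deformations of $\cO(G)$, and $H_{i,i+1}=Q(G)$.

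\begin{lemma}\label{strict}
There are isomorphisms $u_{ijk}:\cE_{ik}\to\cE_{ij}\boxtimes\cE_{jk}$ on $X_{ij}\times X_{jk}$ such that
\begin{equation}\label{uu}
u_{012}\,u_{023}=u_{123}\,u_{013}.
\end{equation}
\end{lemma}

\begin{proof}
Let $M$ be a point. Then $M_i=Y^{3-i}$ and $Q(M_i)=\C[[\hbar]]$. Choose gauges $\mathcal P_i$ on $M_i$, and isomorphisms $v_{ij}:\mathcal P_i\to\cE_{ij}\boxtimes\mathcal P_j$ on $X_{ij}\times M_j$.

By Lemmas \ref{gauge} and \ref{product}, the isomorphisms $\cE_{ik}\to\cE_{ij}\boxtimes\cE_{jk}$ form a torsor under the group $1+\hbar H_{ij}\otimes H_{jk}$. So do the isomorphisms $\cE_{ik}\boxtimes\mathcal P_k\to\cE_{ij}\boxtimes\cE_{jk}\boxtimes\mathcal P_k$. Hence $u\mapsto u\boxtimes1$ is a bijection between these two sets, and there is a unique $u_{ijk}$ with
\[
u_{ijk}\,v_{ik}=v_{jk}\,v_{ij}.
\]
Then
\[
u_{012}u_{023}v_{03}=u_{012}v_{23}v_{02}=v_{23}v_{12}v_{01}=u_{123}v_{13}v_{01}=u_{123}u_{013}v_{03},
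\]
and we cancel $v_{03}$.
\end{proof}

Pull--back followed by conjugation with $u_{ijk}$ defines homomorphisms $\Delta_{ijk}:H_{ik}\to H_{ij}\otimes H_{jk}$. They lift the coproduct of $\cO(G)$, and by (\ref{uu})
\begin{equation}\label{DD}
(\Delta_{012}\otimes1)\Delta_{023}=(1\otimes\Delta_{123})\Delta_{013}.
\end{equation}
We reduce these four maps to one by the classical argument for the generalized associativity equation \cite{ABH}.

\begin{lemma}\label{hopf}
The deformations $H_{ij}$ can be identified with $Q(G)$ in such a way that all the $\Delta_{ijk}$ become the same map $\Delta$, which makes $Q(G)$ a Hopf algebra.
\end{lemma}

\begin{proof}
Inversion is anti--Poisson and has differential $-1$ at the unit. By Lemma \ref{character}, each $H_{i,i+1}$ has a character $\varepsilon_{i,i+1}$ lifting the counit. By (\ref{DD}) these extend uniquely to characters $\varepsilon_{ij}$ of $H_{ij}$ satisfying $\varepsilon_{ik}=(\varepsilon_{ij}\otimes\varepsilon_{jk})\Delta_{ijk}$.

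Define $e_{ij}:H_{03}\to H_{ij}$ as the iterated coproduct $H_{03}\to H_{0i}\otimes H_{ij}\otimes H_{j3}$ followed by $\varepsilon_{0i}\otimes1\otimes\varepsilon_{j3}$. The first factor is omitted if $i=0$, and the last if $j=3$. The map $e_{ij}$ is the identity modulo $\hbar$, so it is an isomorphism. By (\ref{DD}),
\[
(\varepsilon_{ij}\otimes1)\Delta_{ijk}\,e_{ik}=e_{jk},\qquad (1\otimes\varepsilon_{jk})\Delta_{ijk}\,e_{ik}=e_{ij},\qquad \varepsilon_{ij}e_{ij}=\varepsilon_{03}.
\]
Identify all the $H_{ij}$ by means of the $e_{ij}$. Then $\varepsilon=\varepsilon_{03}$ is a two--sided counit for every $\Delta_{ijk}$. Applying $\varepsilon$ to the first, second and third factor of (\ref{DD}) gives respectively
\[
\Delta_{023}=\Delta_{123},\qquad\Delta_{023}=\Delta_{013},\qquad\Delta_{012}=\Delta_{013}.
\]
Now (\ref{DD}) is coassociativity. An antipode exists because it exists modulo $\hbar$.
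\end{proof}

\subsection{The coaction}

We keep the $\cE_{ij}$, the $u_{ijk}$ and the Hopf algebra $Q(G)$ fixed. Below, $H^2(G,\cdot\,)$ denotes the cohomology of rational $G$--modules. It vanishes when $G$ is reductive.

\begin{theorem}\label{coaction}
Let $G$ be a Poisson group with a dressing compactification, and let $(M,\sigma)$ be an affine Poisson $G$--variety with $H^2(G,\cO(M))=0$. Then the canonical quantization $Q(M,\sigma)$ is a comodule algebra over $Q(G)$, with a coaction lifting the action of $G$.
\end{theorem}

\begin{proof}
Choose gauges $\cF_i$ on $M_i$ and isomorphisms $w_{ij}:\cF_i\to\cE_{ij}\boxtimes\cF_j$. The algebras $A_i=Q(M_i)$ are deformations of $\cO(M)$, and $A_3=Q(M)$. We claim that the $w_{ij}$ can be chosen so that
\begin{equation}\label{uw}
u_{ijk}\,w_{ik}=w_{jk}\,w_{ij}\qquad(0\le i<j<k\le3).
\end{equation}

Suppose that (\ref{uw}) holds modulo $\hbar^N$, where $N\ge1$. Modulo $\hbar^{N+1}$ we then have
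\[
u_{ijk}w_{ik}=(1+\hbar^N\varphi_{ijk})\,w_{jk}w_{ij},\qquad\varphi_{ijk}\in\cO(G\times G\times M).
\]
Compose both sides of (\ref{uu}) with $w_{03}$ and compare each of them with $w_{23}w_{12}w_{01}$. This gives
\begin{equation}\label{pentagon}
\varphi_{023}(gg',g'',x)+\varphi_{012}(g,g',g''x)=\varphi_{013}(g,g'g'',x)+\varphi_{123}(g',g'',x).
\end{equation}
Replacing $w_{ij}$ by $(1+\hbar^Nf_{ij})w_{ij}$, with $f_{ij}\in\cO(G\times M)$, subtracts from $\varphi_{ijk}$ the function
\begin{equation}\label{coboundary}
f_{jk}(g',x)-f_{ik}(gg',x)+f_{ij}(g,g'x).
\end{equation}

Consider the tensor product of $\cO(M)$ with four copies of the complex $\C\to\cO(G)$, indexed by $0,1,2,3$. It has cohomology only in the top degree. Its first terms therefore form an exact sequence
\[
0\to\cO(M)\to K^0\to K^1\to K^2\to K^3,\qquad K^p=\bigoplus_{i_0<\dots<i_p}\cO(G^{p+1}\times M).
\]
Under the diagonal action the $K^p$ are injective rational $G$--modules. So the complex of invariants $(K^\bullet)^G$ has cohomology $H^2(G,\cO(M))=0$ in degree two. The functions $\varphi_{ijk}(g_i^{-1}g_j,g_j^{-1}g_k,g_k^{-1}x)$ define an element of $(K^2)^G$. Equation (\ref{pentagon}) says that it is a cocycle, and the coboundaries are the expressions (\ref{coboundary}). Thus we can achieve (\ref{uw}) modulo $\hbar^{N+1}$, and the claim follows by induction.

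The $w_{ij}$ now define homomorphisms $\delta_{ij}:A_i\to H_{ij}\otimes A_j$ with
\begin{equation}\label{dd}
(\Delta_{ijk}\otimes1)\delta_{ik}=(1\otimes\delta_{jk})\delta_{ij}.
\end{equation}
Identify $A_j$ with $A_0$ by the isomorphism $(\varepsilon_{0j}\otimes1)\delta_{0j}$, and identify the $H_{ij}$ as in Lemma \ref{hopf}. By (\ref{dd}) we then have $(\varepsilon\otimes1)\delta_{ij}=1$ for all $i<j$. Take $(i,j,k)=(0,1,2)$ in (\ref{dd}). Applying $\varepsilon$ to the first factor gives $\delta_{02}=\delta_{12}$, and applying it to the second gives $\delta_{02}=\delta_{01}$. This common map is the required coaction.
\end{proof}

\noindent\emph{Remark.} The proof works modulo $\hbar^N$ for any covariant $\sigma$ with $[\hbar\sigma,\hbar\sigma]=0$ modulo $\hbar^N$. If this equation holds modulo $\hbar^{N+1}$, then the $\cF_i$ and $w_{ij}$ chosen modulo $\hbar^N$ can be lifted, and the coaction lifts with them.

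\section{Covariant star products}

From now on $G$ is simple and simply connected, and $\cO_q(G)$ is the Drinfeld--Jimbo deformation of $\cO(G)$ with $q=e^\hbar$. We let $\pi$ be its classical limit. This is the standard structure $\pi=r^L-r^R$, where $r\in\wedge^2\g$ is the standard $r$--matrix and the superscripts denote left and right invariant extensions.

\subsection{The acting quantum group}

We must recognize the Hopf algebra which coacts in Theorem \ref{coaction}. The argument combines the usual deformation theory of $\cO(G)$ (see \cite{GS}) with a toric chart.

By \cite[Lemma 2.12]{BFZ}, applied to the open double Bruhat cell, there are generalized minors $x_1,\dots,x_d$ which identify an open set $U\subset G$ with the torus $(\C^*)^d$. They are weight vectors for both the left and the right action of the maximal torus. By \cite[Theorem 10.1]{BZ} they lift to quantum minors $X_i\in\cO_q(G)$ satisfying $X_iX_j=q^{\lambda_{ij}}X_jX_i$. In particular $\{x_i,x_j\}=\lambda_{ij}x_ix_j$.

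\begin{lemma}\label{DJ}
The Hopf algebra of Lemma \ref{hopf} is isomorphic to $\cO_q(G)$.
\end{lemma}

\begin{proof}
Put both structures on $\cO(G)[[\hbar]]$ and suppose that they agree modulo $\hbar^N$. Modulo $\hbar^{N+1}$ their commutators differ by $\hbar^N\beta$, where $\beta$ is a multiplicative bivector.

If $\beta=0$, the difference of the two structures defines a commutative first order deformation of the Hopf algebra $\cO(G)$. This deformation is trivial, since reductive groups are rigid \cite[Exp.~XXIV]{SGA}. So a linear change of the form $1+O(\hbar^N)$ makes the structures agree modulo $\hbar^{N+1}$. For $N=1$ we do have $\beta=0$. For $N\ge2$ it remains to achieve $\beta=0$ by a change of the form $1+O(\hbar^{N-1})$.

Since $G$ is semisimple, $\beta=b^L-b^R$ for some $b\in\wedge^2\g$. The Jacobi identity at order $\hbar^{N+1}$ gives $[\pi,\beta]=0$. Hence $[r,b]$ is invariant, so it is a multiple $a[r,r]$. Thus $b-ar$ is a cocycle in $(\wedge^\bullet\g,[r,\cdot\,])$, which is the Chevalley--Eilenberg complex of $\g^*$. The Cartan subalgebra of $\g^*$ acts diagonally on the nilradical, with weights in an open half space. So the cohomology of this complex is $\wedge^\bullet\mathfrak t$, where $\mathfrak t\subset\g$ is the Cartan subalgebra. We get
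\[
b=ar+b_0+[r,\eta],\qquad b_0\in\wedge^2\mathfrak t,\quad \eta\in\g .
\]
Lift $\eta$ to $\hat\eta\in U_q(\g)$, and act on $\cO_q(G)$ by the transpose of conjugation with $\exp(\hbar^{N-1}\hat\eta)$. This preserves the coproduct. It preserves the product modulo $\hbar^N$, because $\hat\eta$ is primitive modulo $\hbar$, and it changes $b$ by the cobracket of $\eta$. We may therefore assume $\eta=0$. Then $\beta(dx_i,dx_j)=\beta_{ij}x_ix_j$ with constants $\beta_{ij}$.

Regard the $X_i$ as elements of $Q(G)$, and map them to $Q(U)$. There
\begin{equation}\label{commutator}
e^{-\hbar\lambda_{ij}}X_iX_jX_i^{-1}X_j^{-1}=1+\hbar^N\beta_{ij}+O(\hbar^{N+1}).
\end{equation}
By fact (4), $Q(U)$ is the quantum torus with $z_iz_j=e^{\hbar\lambda_{ij}}z_jz_i$. The constant term is a trace $\operatorname{tr}$ on it. So $\operatorname{tr}\circ\log$ is a homomorphism on the group $1+\hbar Q(U)$, invariant under conjugation by all units. Write $X_i=z_ia_i$ with $a_i\in1+\hbar Q(U)$. The left side of (\ref{commutator}) is then a product of conjugates of $a_i$, $a_j$, $a_i^{-1}$ and $a_j^{-1}$, so $\operatorname{tr}\circ\log$ vanishes on it. Hence all $\beta_{ij}$ are zero, and $\beta=0$.
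\end{proof}

\subsection{The covariance criterion}

Let $M$ be an affine $G$--variety. A deformation $A$ of $\cO(M)$ is \emph{covariant} if it has a structure of comodule algebra $A\to\cO_q(G)\otimes A$ lifting the action. Equivalently, $A$ is a $U_q(\g)$--module algebra deforming the $\g$--module algebra $\cO(M)$.

\begin{lemma}\label{compare}
Suppose that two such comodule algebras, defined modulo $\hbar^{N+1}$, agree modulo $\hbar^N$, where $N\ge1$. Then their commutators differ by $\hbar^N\beta$ for an invariant bivector $\beta$. If $\beta=0$, they are isomorphic by a map which is the identity modulo $\hbar^N$.
\end{lemma}

\begin{proof}
The difference of the coactions defines an extension of the $G$--module $\cO(M)$ by itself. This extension splits, so after a linear change $1+O(\hbar^N)$ the coactions are equal. The difference of the products is then a $G$--equivariant Hochschild $2$--cocycle, and $\beta$ is its skew part.

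If $\beta=0$, this cocycle defines a commutative square zero extension of $\cO(M)$ with an action of $G$. The extension splits because $M$ is smooth. Its splittings form a torsor under the rational $G$--module of vector fields on $M$, so one of them is invariant.
\end{proof}

\begin{theorem}\label{main}
Let $M$ be a smooth affine $G$--variety. A deformation of $\cO(M)$ is covariant under $\cO_q(G)$, $q=e^\hbar$, if and only if its Kontsevich class contains a covariant Poisson structure.
\end{theorem}

\begin{proof}
If $\sigma$ is covariant, then $Q(M,\sigma)$ is covariant by Example 2, Theorem \ref{coaction} and Lemma \ref{DJ}.

Conversely, let $A$ be covariant. For each $N\ge2$ we construct a covariant $\sigma$ with $[\hbar\sigma,\hbar\sigma]=0$ modulo $\hbar^N$, a coaction on $Q(M,\sigma)$ modulo $\hbar^N$ as in Theorem \ref{coaction}, and an isomorphism of comodule algebras $Q(M,\sigma)\simeq A$ modulo $\hbar^N$. Each step will lift the previous one.

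For $N=2$, take the Poisson bracket induced by $A$. It is covariant, and Lemma \ref{compare} gives the isomorphism.

Suppose the data are given modulo $\hbar^N$. Since $A/\hbar^N$ extends to $A/\hbar^{N+1}$, fact (3) gives $[\hbar\sigma,\hbar\sigma]=0$ modulo $\hbar^{N+1}$. By the remark after Theorem \ref{coaction}, the comodule algebra $Q(M,\sigma)$ lifts modulo $\hbar^{N+1}$. By Lemma \ref{compare}, the commutator of $A$ exceeds that of $Q(M,\sigma)$ by $\hbar^N\beta$ with $\beta$ invariant.

Replace $\hbar\sigma$ by $\hbar\sigma+\hbar^N\beta$. The new $\sigma$ is covariant, it satisfies the same equation modulo $\hbar^{N+1}$, and nothing has changed modulo $\hbar^N$. Lift the coaction again. By fact (3) the commutators now agree, so Lemma \ref{compare} lifts the isomorphism. Passing to the limit gives a covariant Poisson structure $\sigma$ with $Q(M,\sigma)\simeq A$.
\end{proof}

\noindent{\bf Example:} Suppose that $M$ has no nonzero invariant bivector, as happens for a symmetric space $G/K$ which is not of Hermitian type. Then $M$ has at most one covariant bivector, and every covariant deformation of $\cO(M)$ is its canonical quantization.

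\section{Complex Grassmannians}

\subsection{Reflection equation algebras}

Let $G=SL(n,\C)$, $V=\C^n$ and $n=k+l$ with $k,l\ge1$. Let $M$ be the variety of idempotents $P\in\End V$ of rank $k$. The Hermitian idempotents form the Grassmannian $Gr_k^n\C$, and $M$ is its complexification. The isotropy representation is the sum of an irreducible module and its dual, on which the centre of the stabilizer acts with opposite nonzero weights. So $M$ has no nonzero invariant vector field, and its invariant bivectors are the multiples of a nondegenerate bivector $\rho$.

Let $S\in\End(V\otimes V)[[\hbar]]$ be the braiding of the vector representation of $U_q(\g)$, normalized by $(S-q)(S+q^{-1})=0$. For a matrix $L$ put $L_2=1\otimes L$. The \emph{reflection equation} is
\begin{equation}\label{RE}
SL_2SL_2=L_2SL_2S .
\end{equation}

Consider the complete algebra generated over $\C[s][[\hbar]]$ by the entries of $L$, subject to (\ref{RE}) and to $P^2=P$, where $P=L-s$. Donin and Mudrov \cite[Section 3.3]{DM1} proved that it is a covariant deformation of the algebra of functions of $s\in\C$ and of an idempotent matrix $P$. It is a direct product of factors indexed by the rank of $P$. Let $B$ be the factor of rank $k$, and let $B_s$ be its specialization at $s\in\C[[\hbar]]$.

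Substituting $L=P+s$ in (\ref{RE}) gives
\[
SP_2SP_2-P_2SP_2S=s\,(q-q^{-1})(P_2S-SP_2).
\]
After normalizing $\rho$, the classical limit of $B$ is therefore $\pi_s=\pi_0+s\rho$. The $\pi_s$ are thus all the covariant Poisson structures on $M$. They form the pencil of \cite{KRR}.

Equation (\ref{RE}) is homogeneous in $L$. So a solution satisfying $(L-\mu_1)(L-\mu_2)=0$, with $\mu_1-\mu_2$ invertible, can be rescaled to have eigenvalues $s+1$ and $s$. Only the ratio
\[
\nu=\frac{\mu_1}{\mu_2}=\frac{s+1}{s}
\]
matters. When $s$ and $s+1$ are invertible we also write $B(\nu)$ and $\pi(\nu)$ for $B_s$ and $\pi_s$.

\begin{lemma}\label{hecke}
Let $\mathcal L$ be the determinant of the tautological bundle $\operatorname{im}P$ on $M$.
\begin{enumerate}
\item There is a projective right $B(\nu)$--module deforming $\mathcal L$ whose endomorphism algebra is isomorphic to $B(q^2\nu)$.
\item There is an isomorphism $B(q^{2(k-l)}\nu^{-1})\to B(\nu)$ lifting an automorphism $\omega$ of $M$ which does not depend on $\nu$.
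\end{enumerate}
\end{lemma}

\begin{proof}
Number the factors of $V^{\otimes m}$ from the right. In $\End(V^{\otimes m})\otimes B(\nu)$, let $J_1$ be $L$ acting in the first factor, and let $S_i$ be $S$ acting in the factors $i+1$ and $i$. Put $J_{i+1}=S_iJ_iS_i$.

By (\ref{RE}) these elements give a representation of the Hecke algebra of type $B_m$ with parameters $q,\mu_1,\mu_2$. This algebra deforms the group algebra of the hyperoctahedral group. It is a sum of matrix algebras indexed by pairs $(\alpha_1,\alpha_2)$ of partitions of total size $m$. The $J_i$ commute. On the seminormal basis vector attached to a standard tableau, $J_i$ has eigenvalue $\mu_aq^{2t}$ if $i$ occupies a box of content $t$ in $\alpha_a$ \cite{AK}. Reducing the central idempotents modulo $\hbar$ and using Schur--Weyl duality, we see that a block acts by zero unless $\alpha_1$ has at most $k$ rows and $\alpha_2$ has at most $l$ rows.

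1. Take $m=k$, and let $e$ be the idempotent of the one--dimensional block $(1^k,\emptyset)$. The module $e(V^{\otimes k}\otimes B(\nu))$ deforms $\mathcal L$, so its endomorphism algebra $B'$ is a deformation of $\cO(M)$. The element $L'=J_{k+1}e$ belongs to $\End V\otimes B'$ and equals $L$ modulo $\hbar$. It satisfies (\ref{RE}) because $J_{k+1}$ and $J_{k+2}$ commute.

There are only two admissible ways to add a box to $(1^k,\emptyset)$, and they give the eigenvalues $q^2\mu_1$ and $\mu_2$. Hence $(L'-q^2\mu_1)(L'-\mu_2)=0$. We get a homomorphism $B(q^2\nu)\to B'$ which is the identity modulo $\hbar$, and so is an isomorphism.

2. Take $m=n-1$, and let $W\subset V^{\otimes m}[[\hbar]]$ be the $q$--exterior power. The central element $J_1\cdots J_m$ defines $L'\in\End W\otimes B(\nu)$. Let $\Sigma$ be the braiding of two groups of $m$ factors in $V^{\otimes2m}$. Then
\[
J_{m+1}\cdots J_{2m}=\Sigma\,J_1\cdots J_m\,\Sigma,
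\]
so $L'$ satisfies the reflection equation for the restriction of $\Sigma$ to $W\otimes W$. The module $W$ is the vector representation twisted by the diagram automorphism of $U_q(\g)$, and this automorphism preserves the universal $R$--matrix. We may therefore identify $W$ with $V[[\hbar]]$ so that $\Sigma$ becomes a scalar multiple of $S$. Then $L'$ satisfies (\ref{RE}).

The only blocks meeting $W\otimes B(\nu)$ are $(1^{k-1},1^l)$ and $(1^k,1^{l-1})$. They give eigenspaces of $L'$ of ranks $k$ and $l$, with eigenvalues
\[
\frac{d}{q^{-2(k-1)}\mu_1},\qquad\frac{d}{q^{-2(l-1)}\mu_2},\qquad\text{where}\quad d=\prod_{t=0}^{k-1}q^{-2t}\mu_1\prod_{t=0}^{l-1}q^{-2t}\mu_2 .
\]
Their ratio is $q^{2(k-l)}\nu^{-1}$. Modulo $\hbar$ the projection onto the first eigenspace is the transpose of $P$, conjugated by a constant matrix. This defines $\omega$, and $L\mapsto L'$ gives the isomorphism after rescaling.
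\end{proof}

\subsection{The canonical quantization}

\begin{theorem}\label{grass}
For every $s\in\C$, the canonical quantization $Q(M,\pi_s)$ is the factor of rank $k$ of the algebra generated by the entries of a matrix $L$ with the relations
\[
SL_2SL_2=L_2SL_2S,\qquad\bigl(L-q^k(s+1)\bigr)\bigl(L-q^{l}s\bigr)=0,\qquad q=e^\hbar .
\]
Modulo $\hbar$ the matrix $L$ equals $P+s$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{main} to the deformation $B$ of $\cO(M\times\C)$. The invariant bivectors on $M\times\C$ form the module $\C[s]\rho$. So $B\simeq Q(M\times\C,\pi_{f(s)})$ for some $f\in s+\hbar\,\C[s][[\hbar]]$.

Compute this quantization with the frame bundle $M^{\rm aff}\times\C$, using the linear coordinate on $\C$. Then $s$ is only a parameter in the construction, and the specializations are the algebras $Q(M,\pi_{f(s)})$. For large $s$ the bivector $\pi_s$ is generically nondegenerate, so both algebras have centre $\C[s][[\hbar]]$. The isomorphism therefore acts on $s$ by a formal change of variable. Absorbing this change in $f$, we get
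\begin{equation}\label{family}
B_s\simeq Q(M,\pi_{f(s)})\qquad\text{for all }s\in\C[[\hbar]].
\end{equation}

It remains to find $f$. Its coefficients are polynomials, so we may assume that $|s|$ is large, that is, $\nu$ is close to $1$. Write (\ref{family}) as $B(\nu)\simeq Q(M,\pi(\phi(\nu)))$, where $\phi(\nu)=\nu+O(\hbar)$.

In this range $\pi(\nu)$ is nondegenerate on the compact manifold $Gr_k^n\C$. Let $p(\nu)$ be the integral of its inverse $2$--form over a projective line. It is a holomorphic function of $\nu$. The same period is defined for formal Poisson structures, and it depends only on the Kontsevich class.

We use the theorem of Bursztyn, Dolgushev and Waldmann \cite{BDW}. Let a star product have nondegenerate Kontsevich class $\sigma$, and pass to the endomorphism algebra of a deformed line bundle $\mathcal L$. Then the $2$--form $(\hbar\sigma)^{-1}$ changes by a closed form representing $\pm2\pi i\,c_1(\mathcal L)$. Together with part 1 of Lemma \ref{hecke}, this gives
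\[
p(\phi(q^2\nu))=p(\phi(\nu))+\kappa\hbar
\]
for a constant $\kappa\ne0$.

The term of order $\hbar$ reads $2\nu\,p'(\nu)=\kappa$, so $p(\nu)=\frac\kappa2\log\nu$ up to a constant. This has two consequences. First, different formal values of $\nu$ with the same constant term give different Kontsevich classes $\pi(\nu)$. Second, $\phi(q^2\nu)=q^2\phi(\nu)$. Thus $\phi(\nu)/\nu$ is fixed by $\exp(2\hbar\nu\partial_\nu)$, so its derivative vanishes, and
\[
\phi(\nu)=\zeta\nu,\qquad \zeta\in1+\hbar\,\C[[\hbar]].
\]

The classical limit of part 2 of Lemma \ref{hecke} shows that $\omega$ sends $\pi(\nu)$ to $\pi(\nu^{-1})$. The canonical quantization is natural for isomorphisms of varieties. So part 2 itself, together with the first consequence above, gives
\[
\phi\bigl(q^{2(k-l)}\nu^{-1}\bigr)=\phi(\nu)^{-1}.
\]
This means $\zeta^2q^{2(k-l)}=1$, hence $\zeta=q^{l-k}$. We conclude that $Q(M,\pi(\nu))\simeq B(q^{k-l}\nu)$, which is the assertion.
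\end{proof}

\emph{\underline{Remarks}}
\begin{enumerate}
\item The structures $\tau_c$ of \cite{CS} depend affinely on $c$. For $c=0,1$ they vanish at the two idempotents $\operatorname{diag}(1_k,0)$ and $\operatorname{diag}(0,1_k)$. These points are also zeros of $\pi_0$ and $\pi_{-1}$, in some order, because they give numerical solutions of (\ref{RE}). Hence $\tau_c=\pi_{-c}$, up to the normalization of $r$ and the exchange $c\leftrightarrow1-c$. Putting $s=-c$ in Theorem \ref{grass} gives the relation stated in the introduction.

\item Numerical solutions of (\ref{RE}) embed the algebras of Theorem \ref{grass} in $\cO_q(G)$ as coideal subalgebras \cite{DM2}, which is the way the quantum Grassmannians of \cite{NDS} are defined. The factors $q^k$ and $q^l$ play the role of the shift by the half sum of the positive roots in the Duflo isomorphism.

\item The results of this paper are formal in $\hbar$ and say nothing about $C^*$--completions. Theorem \ref{coaction} also requires a dressing compactification. Example 1 does not provide one when $\g^*$ is a non algebraic subalgebra of the double, as happens for an irrational twist of the standard structure.
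\end{enumerate}

\end{document}
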